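\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lma}[thm]{Lemma}
\newcommand{\R}{\mathbf{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Scattering on nontrapping perturbations of $\R^3$]{Scattering for the quintic NLS on a dense set of nontrapping perturbations of $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Jao proved that the defocusing energy-critical Schr\"odinger equation is globally wellposed for every nontrapping metric on $\R^3$ that is flat outside a ball, and that solutions scatter if the metric is $C^3$-close to flat. We prove scattering, with spacetime bounds at all energies, for a dense set of such metrics, with no restriction on their size. In fact a single, arbitrarily small, compactly supported perturbation works for all nontrapping metrics that are flat outside a given ball. The main new ingredients are a universal bound for the tail of an almost-periodic solution and a proof that a generic metric forces this tail to radiate.
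\end{abstract}

\maketitle

\section{Introduction}

We study the long-time behavior of solutions to
\begin{equation}\label{e:nls}
i\partial_tu+\Delta_gu=|u|^4u,\qquad u(0)\in\dot H^1(\R^3).
\end{equation}
The metric $g$ is smooth, equals the Euclidean metric $\delta$ outside a compact set, and is nontrapping. The flow preserves the energy
\[
E(u)=\int_{\R^3}\tfrac12|\nabla u|_g^2+\tfrac16|u|^6\,dg .
\]
The question is whether all solutions satisfy
\begin{equation}\label{e:bound}
\|u\|_{L^{10}_{t,x}(\R\times\R^3)}\le C(g,E(u)).
\end{equation}
This bound implies scattering: there are $u_\pm$ with $\|u(t)-e^{it\Delta}u_\pm\|_{\dot H^1}\to0$ as $t\to\pm\infty$.

For $g=\delta$, \eqref{e:bound} is due to Bourgain \cite{B} for radial data and to Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} in general. Killip, Visan and Zhang \cite{KVZ} treated the exterior of a strictly convex obstacle. Jao \cite{Jao} proved that \eqref{e:nls} is globally wellposed for all $g$ as above. Following the Kenig--Merle method \cite{KM}, he also showed that if \eqref{e:bound} fails then there is a nonzero \emph{almost-periodic} solution, that is, a global solution whose orbit is precompact in $\dot H^1$. He excluded such solutions when $\|g-\delta\|_{C^3}$ is small, and suggested that smallness should be unnecessary.

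Smallness enters through the Morawetz identity, which calls for a convex weight with nonpositive bilaplacian. Nontrapping is a condition on high frequencies and does not supply such a weight. The subcritical results of Cassano and D'Ancona \cite{CD} also require a nearly flat principal part. Lafontaine and Shakarov \cite{LS} allow large perturbations for the cubic equation by adding damping, and list the undamped nontrapping problem as open. Lafontaine and Laurent \cite{LL} describe the same difficulty for the quintic wave equation.

We show that every nontrapping metric is a limit of metrics for which \eqref{e:bound} holds.

\begin{thm}\label{t:dense}
There is an absolute constant $C_0$ with the following property. For each $R>0$ there are smooth symmetric $2$-tensors $h_j$, supported in $\{R<|x|\le C_0R\}$ and tending to $0$ in $C^\infty$, such that for every $j$ and \emph{every} smooth nontrapping metric $g_0$ equal to $\delta$ for $|x|\ge R$, the metric $g=g_0+h_j$ is nontrapping, and all finite-energy solutions of \eqref{e:nls} obey \eqref{e:bound} and scatter.
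\end{thm}

The perturbations $h_j$ depend neither on $g_0$ nor on the energy. They exist because scattering is generic in the following sense. Let $\cX$ be the Fr\'echet space of smooth symmetric $2$-tensors on $\{|x|\ge\frac12\}$ that vanish for $|x|\ge1$.

\begin{thm}\label{t:generic}
There exist $c,\eps>0$, an integer $k$, and a meagre set $\mathcal B\subset\cX$ such that the following holds. Let $\mathcal M$ be the set of smooth nontrapping metrics which equal $\delta$ outside the unit ball and satisfy $\|g-\delta\|_{C^k(|x|\ge c)}<\eps$. If $g\in\mathcal M$ and the restriction of $g-\delta$ to $\{|x|\ge\frac12\}$ is not in $\mathcal B$, then \eqref{e:bound} holds. In particular, \eqref{e:bound} holds for a residual set of $g\in\mathcal M$.
\end{thm}

The set $\mathcal M$ is open in the class considered in \cite{Jao} and contains a dilate of every metric in that class. We do not prove \eqref{e:bound} for every nontrapping metric, and we do not know whether $\mathcal B$ can be taken empty.

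The proof excludes almost-periodic solutions by studying only their tails. We first show that, far enough from the region where $g$ is large, such a solution is small, with bounds independent of its energy. The spherical harmonic of degree $\ell$ of a small tail that does not radiate decays like $|x|^{-\ell}$. A ripple of high degree in the metric is therefore visible against the background, even though it is small in $C^\infty$. It produces radiation unless the time frequencies of $\partial_ru$ lie in a half-line. Further radial perturbations pass this spectral condition on to nonlinear expressions in $u$, and this leaves only standing waves, which do not exist.

Several ingredients have precedents. Duhamel formulas from both ends of time were used to study almost-periodic solutions by Tao \cite{T1} and, with an incoming/outgoing decomposition, by Killip, Tao and Visan \cite{KTV}. Tao \cite{T2} obtained energy-independent bounds from virial identities for radial solutions in high dimensions. Analyticity in time of compact trajectories, and its use in unique continuation, go back to Hale--Raugel \cite{HR} and Joly--Laurent \cite{JL}; see \cite{Lo} for the NLS. That radiation should destroy localized oscillations is the theme of \cite{Sig,SW}. Our detection of radiation is in the spirit of the theory of non-scattering media \cite{BPS}, and the reduction to a single frequency recalls \cite{KK}.

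\medskip
\textbf{Outline of paper.} Section~\ref{s:prelim} records notation and tools. Section~\ref{s:reg} proves regularity and decay of almost-periodic solutions, and Section~\ref{s:univ} makes the decay universal. Section~\ref{s:rad} derives the spectral condition, which is used in a category argument in Section~\ref{s:gen}. The theorems are proved in Section~\ref{s:end}.

\section{Preliminaries}\label{s:prelim}

\subsection{Notation}
We write
\[
F(z)=|z|^4z,\quad \cP=i\partial_t+\Delta_g,\quad A_R=\{R\le|x|\le4R\},\quad w^R(t,x)=R^{1/2}w(R^2t,Rx).
\]
If $u$ solves \eqref{e:nls}, then $u^R$ solves it for the metric $g(R\,\cdot)$. The ball of radius $R$ about $0$ is $B_R$. The $L^q_u$ norm in time is the supremum of the $L^q$ norms over unit intervals. The $P_N$ are Euclidean Littlewood--Paley projections, $Z$ is any of the fields $x_i\partial_j-x_j\partial_i$, and \emph{radial} means $O(3)$-invariant. We fix a smooth radial $0\le\chi\le1$ which vanishes on $B_1$ and equals $1$ outside $B_2$.

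\subsection{Known results}
Let $g$ be nontrapping and Euclidean outside $B_1$. On an interval $J\ni t_0$ of length at most $1$ we have the Strichartz and local smoothing estimates (\cite{ST,Doi}; see also \cite[Section 2]{Jao})
\begin{equation}\label{e:str}
\|\nabla w\|_{L^\infty L^2\cap L^2L^6}+C_R^{-1}\|w\|_{L^2H^{3/2}(B_R)}\lesssim\|\nabla w(t_0)\|_{L^2}+\|\nabla\cP w\|_{L^1L^2}.
\end{equation}

\begin{thm}[{\cite[Section 7]{Jao}}]\label{t:jao}
Equation \eqref{e:nls} is globally wellposed in $\dot H^1$. If \eqref{e:bound} fails, it has a nonzero almost-periodic solution.
\end{thm}

By compactness and the stability theory in \cite[Section 2]{Jao}, every almost-periodic solution has $\nabla u\in L^2_uL^6$.

For real $a\in C_0^\infty$ put $B_aw=2\jp{\nabla a,\nabla w}_g+(\Delta_ga)w$. The Morawetz identity is
\begin{equation}\label{e:mor}
\frac d{dt}\im\int\bar w\jp{\nabla a,\nabla w}_g\,dg=\int2\Hess a(\nabla w,\nabla\bar w)-\tfrac12(\Delta_g^2a)|w|^2+\re(\cP w\,\overline{B_aw})\,dg.
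\end{equation}
If $\cP w=F(w)$, the last term integrates to $\frac23\int(\Delta_ga)|w|^6dg$.

\subsection{Unique continuation}

\begin{lma}\label{l:uc}
Let $\Omega\subset\R^3$ be open and connected. Let $w$ be smooth on $\R\times\Omega$, with $|\cP w|\le C|w|$ and $|\partial_t^jw|\le C^{j+1}j!$ for all $j$. If $w=0$ on $\R\times B$ for some ball $B\subset\Omega$, then $w=0$.
\end{lma}

\begin{proof}
Regard $W=w/\cosh t$ as an $L^2_t$-valued function of $x$. It is holomorphic in a strip, so its Fourier transform in $t$ decays exponentially. Hence, for all $\Lambda\ge1$,
\[
\|\Delta_gW(x)\|\lesssim\|W(x)\|+\|W_t(x)\|\lesssim\Lambda\|W(x)\|+e^{-c_1\Lambda}.
\]
If $W\ne0$, choose a closed ball in $\Omega$, with center $x_1$, that meets $\supp W$ only at a boundary point $x_0$. Let $\phi=e^{-\beta|x-x_1|^2}-e^{-\beta|x_0-x_1|^2}$ with $\beta$ large. The elliptic Carleman estimate \cite[Chapter VIII]{H} states that $\lambda^{3/2}\|e^{\lambda\phi}v\|_2\lesssim\|e^{\lambda\phi}\Delta_gv\|_2$ for large $\lambda$ and $v$ supported near $x_0$. Apply it to $v=\zeta W$, where $\zeta$ is a cutoff equal to $1$ near $x_0$, and take $\Lambda=\lambda^{5/4}$. This gives $\|e^{\lambda\phi}\zeta W\|_2\lesssim e^{-c_2\lambda}$. So $W=0$ near $x_0$, a contradiction.
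\end{proof}

\subsection{Hardy functions}
Let $H^\infty$ be the space of bounded functions of $t\in\R$ with Fourier support in $[0,\infty)$. These are the boundary values of bounded holomorphic functions in the upper half-plane. The space is closed under bounded pointwise limits.

\begin{lma}\label{l:hardy}
If $f$ is continuous and $|f|^{4m}f\in H^\infty$ for $m=0$, $m=1$ and infinitely many other integers $m$, then $|f|$ is constant.
\end{lma}

\begin{proof}
Assume $f\not\equiv0$, and let $f_m$ be the holomorphic extension of $|f|^{4m}f$. Then $f_1^m=f_mf_0^{m-1}$, since this holds on $\R$. Thus $|f_1/f_0|^m|f_0|\le\|f\|_\infty^{4m+1}$. Letting $m\to\infty$ shows that $f_1/f_0$ is bounded. Its boundary value $|f|^4$ is real, so it is constant.
\end{proof}

\section{Regularity of almost-periodic solutions}\label{s:reg}

In this section $g$ is nontrapping and Euclidean outside $B_1$.

\begin{prop}\label{p:reg}
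Every almost-periodic solution is smooth. With constants depending on $u$,
\[
|\partial_t^ju|\le C^{j+1}j!,\qquad|\partial_x^\alpha u|\le C_\alpha\jp x^{-1-|\alpha|},\qquad|Zu|+\jp x|\nabla Zu|\le C\jp x^{-2}.
\]
\end{prop}

\subsection{Exterior estimates}
Call $w\in L^\infty\dot H^1$ \emph{tight} if $\|\nabla w\|_{L^\infty L^2(|x|>R)}\to0$ as $R\to\infty$. For such $w$ set
\[
f=(i\partial_t+\Delta)(\chi w)=\chi\cP w+[\Delta,\chi]w .
\]
By the dispersive estimate, $e^{-iT\Delta}\chi w(T)\rightharpoonup0$ as $T\to\pm\infty$. So $\chi w$ is given by the Duhamel integral from either end of time.

Given a unit vector $\mathbf e$, write $1=a_++a_-$, where $a_\pm(\xi)$ is smooth off the origin, homogeneous of degree $0$, and supported in $\{\pm\xi\cdot\mathbf e\le|\xi|/4\}$. Then $\chi w=\cG f$, where
\[
\cG f(t)=\sum_NP_N\Bigl(-i\int_{-\infty}^ta_+(D)e^{i(t-s)\Delta}f(s)\,ds+i\int_t^\infty a_-(D)e^{i(t-s)\Delta}f(s)\,ds\Bigr).
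\]
The kernel $K_N(t,z)$ of the $N$th term is $O(\min(N^3,|t|^{-3/2}))$. Hence
\begin{equation}\label{e:K1}
\|P_N\cG f\|_{L^\infty_{t,x}}\lesssim N\|P_Nf\|_{L^\infty L^1}.
\end{equation}
If $z\cdot\mathbf e\ge|z|/2$, or if $|z|\lesssim|t|^{1/2}$, nonstationary phase gives $|\partial_z^\alpha K_N|\lesssim_L N^{3+|\alpha|}(1+N|z|+N^2|t|)^{-L}$. In these two regions, therefore,
\begin{equation}\label{e:K2}
\sum_N|\partial_z^\alpha K_N(t,z)|\lesssim(|z|+|t|^{1/2})^{-3-|\alpha|}.
\end{equation}

For $R\ge32$ we decompose $f=f_{in}+f_{out}$, where
\[
f_{out}=\chi(16x/R)^5f=\sum_\rho f_\rho,\qquad f_\rho=[\chi(x/\rho)^5-\chi(x/2\rho)^5]f,
\]
and $\rho$ runs over $2^jR$, $j\ge-4$. Thus $f_{in}$ is supported in $B_{R/8}$ and $f_\rho$ in $A_\rho$.

\begin{lma}\label{l:ext}
Let $w$ be tight and $f\in L^\infty L^1$. Put $I(R)=\sup_{|J|=R^2}R^{-2}\int_J\|f(t)\|_{L^1}dt$. For $R\ge32$ and $\sigma\ge1$, with constants depending only on $\sigma$,
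\begin{align}
\|\nabla w\|_{L^\infty L^2(A_R)}&\lesssim R^{-1/2}I(R)+\sum_\rho\rho\|\nabla f_\rho\|_{L^2_uL^{6/5}},\label{e:ext1}\\
\|w^R\|_{L^\infty H^{\sigma+1/2}(A_1)}&\lesssim R^{-1/2}I(R)+\sum_\rho\rho^2\|(f_\rho)^\rho\|_{L^\infty H^\sigma}.\label{e:ext2}
\end{align}
\end{lma}

\begin{proof}
Cover $A_R$ by finitely many cones $\{x\cdot\mathbf e>0.9|x|\}$ and use the corresponding $\cG$ on each. There \eqref{e:K2} gives $|\partial^\alpha\cG f_{in}|\lesssim R^{-1-|\alpha|}I(R)$. Next, if $G$ is supported in $B_4$, then
\[
\|\cG G\|_{L^\infty L^2(B_{64})}\lesssim\|G\|_{L^2_uL^{6/5}},\qquad\|\cG G\|_{L^\infty H^{\sigma+1/2}(B_{64})}\lesssim\|G\|_{L^\infty H^\sigma}.
\]
For $|t-s|\le1$ these are the duals of the endpoint Strichartz and local smoothing estimates. For $|t-s|\ge1$ they follow from \eqref{e:K2}. Apply them to the rescalings of $\nabla f_\rho$ and $f_\rho$, and note that $\|v^R\|_{L^\infty H^{\sigma+1/2}(A_1)}\lesssim\|v^\rho\|_{L^\infty H^{\sigma+1/2}(B_{64})}$ for $\rho\ge R/16$.
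\end{proof}

For a solution $u$, define $n_\sigma(R)=\|u^R\|_{L^\infty H^\sigma(A_1)}$. By Moser's inequality, \eqref{e:ext2} gives
\begin{equation}\label{e:rec}
n_{\sigma+1/2}(R)\lesssim_\sigma R^{-1/2}I(R)+\sum_\rho\|u^\rho\|_{L^\infty(\R\times A_1)}^4\,n_\sigma(\rho).
\end{equation}

\subsection{Proof of Proposition \ref{p:reg}}
Constants may depend on $u$ here.

\emph{Step 1: decay in $L^6$.} Let $m(R)=\|u\|_{L^\infty L^6(|x|>R)}$, which tends to $0$, and let $b=m(R/16)^4$. We have $f_{out}=F(\tilde u)$ with $\tilde u=\chi(16x/R)u$, and
\[
\|F(\tilde u(\cdot+z))-F(\tilde u)\|_1\lesssim\|\tilde u\|_6^4\|\tilde u(\cdot+z)-\tilde u\|_3\lesssim b|z|^{1/2}.
\]
So \eqref{e:K1} gives $\|P_N\cG f_{out}\|_\infty\lesssim N^{1/2}b$. For $|x|\ge R$ take $\mathbf e=x/|x|$. As in Hedberg's argument \cite{Hed}, compare $u(x)$ with its mollification at a scale $\lambda\le|x|/100$. If $u^*$ is the maximal function of $|\nabla u|$, we get
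\[
|u(x)|\lesssim\lambda u^*(x)+\lambda^{-1/2}b+|x|^{-1}\|f_{in}\|_{L^\infty L^1}.
\]
Optimizing in $\lambda$ bounds the first two terms by $b^{2/3}(u^*)^{1/3}+b|x|^{-1/2}$. Hence
\[
|u|^6\lesssim b^4\bigl((u^*)^2+|x|^{-2}|u|^2\bigr)+|x|^{-6}\|f_{in}\|_{L^\infty L^1}^6.
\]
By the maximal and Hardy inequalities, for dyadic $R$ and $\rho$,
\[
m(R)\lesssim m(R/16)^{8/3}+R^{-1/2}\Bigl(1+\sum_{1\le\rho\le R/16}\rho^{1/2}m(\rho)^5\Bigr).
\]
Since $m\to0$, this gives $R^{1/4}m(R)\le C+\frac12\max_{\rho\le R}\rho^{1/4}m(\rho)$, so $m(R)\lesssim R^{-1/4}$. Substituting back, $m(R)\lesssim R^{-1/2}$.

\emph{Step 2: a linear estimate.} For $w\in L^\infty\dot H^1$ and a source term $G$, define
\begin{align*}
\|w\|_X&=\|\nabla w\|_{L^2_uL^6}+\sup_{R\ge0}\jp R^{3/8}\|\nabla w\|_{L^\infty L^2(|x|\ge R)},\\
\|G\|_Y&=\|\nabla G\|_{L^1_uL^2}+\sup_{R\ge0}\jp R^{3/2}\bigl(\|G\|_{L^\infty L^{6/5}(|x|\ge R)}+\|\nabla G\|_{L^2_uL^{6/5}(|x|\ge R)}\bigr).
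\end{align*}
We have $X\subset L^4_uL^\infty$, $Y\subset L^\infty L^1$, and $\|w\|_{L^6(|x|\ge R)}\lesssim\|\nabla w\|_{L^2(|x|\ge R)}$. By H\"older's inequality,
\begin{equation}\label{e:prod}
\|w_1\cdots w_5\|_Y\lesssim\|w_1\|_X\cdots\|w_5\|_X .
\end{equation}
The only decay used here is that of the $L^6$ norms, so $F(u)\in Y$ by Step 1. For tight $w$, \eqref{e:ext1} gives
\begin{equation}\label{e:tail}
\|\nabla w\|_{L^\infty L^2(|x|\ge R)}\lesssim R^{-1/2}(\|\nabla w\|_{L^\infty L^2}+\|\cP w\|_Y).
\end{equation}
In particular $u\in X$.

Let $Q(w)$ be a sum of five products, each of $w$ or $\bar w$ with four time translates of $u$ or $\bar u$. We claim that
\begin{equation}\label{e:lin}
\|w\|_X\lesssim\|w\|_{L^\infty\dot H^{-1}}+\|G\|_Y\qquad\text{if }w\in X\text{ and }\cP w=Q(w)+G .
\end{equation}
Let $S=\|w\|_X+\|G\|_Y$, so that $\|\cP w\|_Y\lesssim S$. Use \eqref{e:tail} outside a large ball, and local smoothing and interpolation inside it. For every $\kappa>0$ this gives
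\[
\|\nabla w\|_{L^2_uL^2}\le\kappa S+C_\kappa\|w\|_{L^\infty\dot H^{-1}}.
\]
Each unit interval thus contains a time at which $\|\nabla w\|_2$ obeys this bound. Starting from that time, apply \eqref{e:str} on boundedly many subintervals on which the translates of $u$ are small in $L^4L^\infty$. With a constant independent of $\kappa$, we find
\[
\|\nabla w\|_{L^\infty L^2\cap L^2_uL^6}\lesssim\kappa S+C_\kappa\|w\|_{L^\infty\dot H^{-1}}+\|G\|_Y.
\]
By \eqref{e:tail}, the weighted part of $\|w\|_X$ is $O(R^{3/8}\|\nabla w\|_{L^\infty L^2}+R^{-1/8}S)$ for any $R\ge1$. Taking $R$ large and then $\kappa$ small proves \eqref{e:lin}.

\emph{Step 3: analyticity in time.} Suppose $\partial_t^iu\in X$ for all $i<j$. The equation gives $\partial_t^ju\in L^\infty\dot H^{-1}$. The difference quotients of $\partial_t^{j-1}u$ satisfy the hypothesis of \eqref{e:lin} with $G$ bounded in $Y$, by \eqref{e:prod}. Hence $\partial_t^ju\in X$. Now \eqref{e:lin} for $\partial_t^ju$ shows that $\mu_j=\|\partial_t^ju\|_X/j!$ satisfies
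\[
\mu_j\le C\mu_{j-1}+C\sum_{\substack{j_1+\dots+j_5\in\{j-1,j\}\\ j_1,\dots,j_5<j}}\mu_{j_1}\cdots\mu_{j_5}.
\]
So the $\mu_j$ are majorized by the Taylor coefficients of the solution $y(z)$, $y(0)=\mu_0$, of
\[
y-\mu_0=Cz(y+y^5)+C\bigl(y^5-\mu_0^5-5\mu_0^4(y-\mu_0)\bigr).
\]
This solution is analytic by the implicit function theorem. Since $X\subset L^4_uL^\infty$, Sobolev embedding in $t$ gives $|\partial_t^ju|\le C^{j+1}j!$. By elliptic regularity for $\Delta_gu=F(u)-iu_t$ and its time derivatives, all derivatives of $u$ are bounded.

\emph{Step 4: pointwise decay.} Interpolating between Steps 1 and 3 gives $|u|\lesssim\jp x^{-1/2+\kappa}$ for every $\kappa>0$. Also $I(R)\lesssim1$, and $n_1(R)\lesssim R^{-1/2}$ by \eqref{e:tail}. Two applications of \eqref{e:rec} give $n_2(R)\lesssim R^{-1/2+8\kappa}$. As $H^2(A_1)\subset L^\infty$, further applications give $n_\sigma(R)\lesssim_\sigma R^{-1/2}$ for all $\sigma$. This is the second assertion.

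Finally, repeat the proof of \eqref{e:ext2} for $w=Zu$. The source is $Zf=O(\jp x^{-5})$, and $(Zf)_{in}$ has mean zero at each time. Its contribution therefore gains a factor $R^{-1}$, by \eqref{e:K2}. The sum over $\rho$ is $O(R^{-5/2})$. Thus $\|(Zu)^R\|_{L^\infty H^3(A_1)}\lesssim R^{-3/2}$, which is the last assertion. \qed

\section{A universal bound}\label{s:univ}

We now remove the dependence on $u$, and on the metric near the origin.

\begin{prop}\label{p:univ}
For every $\eta>0$ there are $c,\eps>0$ and $k$ such that the following holds. If $g$ is nontrapping, Euclidean outside $B_1$, and $\|g-\delta\|_{C^k(|x|\ge c)}\le\eps$, then every almost-periodic solution satisfies
\begin{equation}\label{e:small}
|\partial_t^j\partial_x^\alpha u|\le\eta|x|^{-1-|\alpha|}\qquad\text{for }|x|>\tfrac12,\quad j+|\alpha|\le10 .
\end{equation}
\end{prop}

The Morawetz identity will give smallness only on average in time. To upgrade it we use the following lemma. A frequency-localized Morawetz inequality (compare \cite{CKSTT}) plays in it the part that the local energy inequality plays in \cite{CKN}.

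\begin{lma}\label{l:epsreg}
There is $k$ such that for each $R_1\ge1$ there are $\eps_1,C_1>0$ with the following property. Let $\Omega=\{\frac1{16}\le|x|\le4R_1\}$, and let $u$ be a smooth solution of $\cP u=F(u)$ on $\R\times\Omega$. Suppose that $\|u\|_{L^\infty C^k(A_{R_1})}\le1$ and
\[
\|g-\delta\|_{C^k(\Omega)}+\|\nabla u\|_{L^2_uL^2(\Omega)}+\|u\|_{L^6_uL^6(\Omega)}\le\eps_1 .
\]
Then $\|u\|_{L^\infty C^{23}(1/4\le|x|\le4R_1)}\le C_1$.
\end{lma}

\begin{proof}
Put $L=120$ and $k=4L$. Constants may depend on $R_1$. Let $v=\zeta u$, where $\zeta$ is supported in the interior of $\Omega$ and equals $1$ for $\frac18\le|x|\le R_1$. Changing $g$ off $\supp\zeta$, we may assume that $g-\delta$ is compactly supported and $O(\eps_1)$ in $C^k(\R^3)$. Then $\cP v=F(v)+e_1+e_2$. Here $e_1$ is supported in $B_{1/8}$ and bounded in $L^{6/5}_uL^{6/5}$, and $e_2$ is supported in $A_{R_1}$ and bounded in $L^\infty C^{k-1}$.

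Let $S_j$ be the usual multiplier whose symbol is $1$ for $|\xi|\le2^j$ and $0$ for $|\xi|\ge2^{j+1}$. Set
\[
\phi_j=S_jv,\qquad w_j=v-\phi_j,\qquad\Omega_j=\{|x|>\tfrac14-\tfrac1{j+8}\}.
\]
We prove by induction that
\begin{equation}\label{e:dj}
d_j:=\|\nabla w_j\|_{L^2_uL^2(\Omega_j)}+\|w_j\|_{L^6_uL^6(\Omega_j)}^3\le2^{-Lj}.
\end{equation}
For any fixed $j_0$ this holds for $j\le j_0$ if $\eps_1$ is small. Let $j>j_0$ and $N=2^j$. The constants below do not depend on $j_0$.

The boundaries of $\Omega_i$ and $\Omega_{i+1}$ are at distance $\gtrsim\jp i^{-2}$. At that distance the kernel of $S_i$ and its derivatives are smaller than any power of $2^{-i}$. For $|i-j|\le5$ we have $w_i=(1-S_i)w_{j-6}$. So, in spacetime norms over $J\times\Omega_{j-2}$ with $|J|=1$,
\begin{equation}\label{e:wi}
\|\nabla w_i\|_2+N\|w_i\|_2+\|w_i\|_6^3\lesssim N^{-L},\qquad\|w_i\|_5^5\le\|w_i\|_2^{1/2}\|w_i\|_6^{9/2}\lesssim N^{-1/2-2L}.
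\end{equation}
Likewise, for $i\le j+5$ the piece $v_i=\phi_i-\phi_{i-1}$ (with $v_0=\phi_0$) is $O(2^{(3-L)i})$ in $L^2_uL^\infty(\Omega_{j-2})$, by Bernstein's inequality. The equation shows that $\partial_tv_i$ is $O(2^{3i})$ in $L^{6/5}_uL^\infty$. Averaging over time intervals of length $2^{-3Li/2}$ gives $|v_i|\lesssim2^{(3-L/4)i}$ on $\R\times\Omega_{j-2}$. Each spatial derivative costs $2^i$, so
\begin{equation}\label{e:phi}
\|\phi_i\|_{L^\infty C^{23}(\Omega_{j-2})}\lesssim1\qquad(i\le j+5).
\end{equation}

Apply \eqref{e:mor} to $w=w_j$ with $a=A(|x|^2/2)$. We take $A$ convex, with $a=0$ outside $\Omega_{j-1}$ and $A'=1$ on $\Omega_j$, and with derivatives of size $O(j^C)$. We cut $a$ off in $5R_1\le|x|\le6R_1$, where $w=-S_jv$ is negligible. Inside that region $\Hess a\ge\frac12A'g$, and $|\nabla a|\lesssim1$ everywhere. So $\|B_aw\|_2\lesssim N^{-L}$. Integrate \eqref{e:mor} against a bump function in $t$. By \eqref{e:wi}, the left side and the term with $\Delta_g^2a$ are $O(j^CN^{-1-2L})$.

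Write $\phi=\phi_j$. Since $S_jF(\phi_{j-5})=F(\phi_{j-5})$,
\begin{align*}
\cP w={}&[F(\phi+w)-F(\phi)]+[F(\phi)-F(\phi_{j-5})]-S_j[F(v)-F(\phi_{j-5})]\\
&+[S_j,\Delta_g]v+(1-S_j)(e_1+e_2).
\end{align*}
We pair these five terms with $B_aw$ in turn.

(1) Let $U(\phi,w)=\frac16|\phi+w|^6-\frac16|\phi|^6-\re(F(\phi)\bar w)$. Then
\[
\re\bigl([F(\phi+w)-F(\phi)]\nabla\bar w\bigr)=\nabla[U(\phi,w)]-d_\phi U\cdot\nabla\phi .
\]
By \eqref{e:phi}, both $U-\frac16|w|^6$ and $d_\phi U$ are $O(|w|^2+|w|^5)$. After integrating by parts, the first term contributes $\frac23\int(\Delta_ga)|w|^6+O(j^CN^{-1/2-2L})$.

(2) The second term is $O(|w_j|+|w_{j-5}|)$ and contributes $O(N^{-1-2L})$.

(3) In the third term, move $S_j$ onto $\sqrt{|g|}\,B_aw$ and write $w=(\phi_{j+5}-\phi_j)+w_{j+5}$. The piece $w_{j+5}$ gives $O(N^{-3L})$ in $L^6$, since the frequencies are separated and the coefficients are smooth. The other piece gives a function that is $O(j^C)$ in $L^\infty$, is $O(N^{-L})$ in $L^2$, and is negligible outside $\Omega_{j-2}$. On $\Omega_{j-2}$ we have $|F(v)-F(\phi_{j-5})|\lesssim|w_{j-5}|+|w_{j-5}|^5$. The contribution is $O(j^CN^{-1/2-2L})$.

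(4) By frequency separation, $[S_j,\Delta_g]\phi_{j-5}=(S_j-1)\Delta_g\phi_{j-5}$ is $O(N^{-3L})$ in $L^2$. If $\gamma$ is a coefficient of $\Delta_g-\Delta$, the kernel of $[S_j,\gamma]\nabla$ is $O(\eps_1N^3\jp{N(x-y)}^{-m})$ for every $m$. Hence $[S_j,\Delta_g]w_{j-5}$ contributes $O(\eps_1N^{-2L})$.

(5) On $\supp a$ the last term is $O(N^{-3L})$ in $L^{6/5}_uC^1$. It is negligible once we move $B_a$ onto it.

The Hessian term and the leading term in (1) control $d_j^2$. Altogether $d_j^2\le C(\eps_1+j^CN^{-1/2})N^{-2L}$. Choosing $j_0$ large and then $\eps_1$ small proves \eqref{e:dj}. The lemma follows from \eqref{e:phi} as $j\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:univ}]
Take $k$ from Lemma \ref{l:epsreg} and let $\eta'>0$ be small. We show that the following holds if $c$ and $\eps$ are small enough.

\emph{Claim.} Suppose $g$ is nontrapping and Euclidean outside $B_1$, and $|\partial^\alpha(g-\delta)|\le\eps|x|^{-|\alpha|}$ for $|x|\ge c$ and $|\alpha|\le k$. If $u$ is almost-periodic and $n_2(R)\le R^{-1/2}$ for $R\ge1$, then $n_{22}(R)\le\eta'R^{-1/2}$ for $R\ge\frac12$.

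The hypothesis on the metric holds for all the dilates $g(2^j\cdot)$, $j\ge0$. By Proposition \ref{p:reg}, the hypothesis on the solution holds for $u^{2^j}$ when $j$ is large. The conclusion for $u^{2^j}$ implies the hypothesis for $u^{2^{j-1}}$. So the conclusion holds for $u$, and \eqref{e:small} follows from Sobolev embedding and the equation.

It remains to prove the claim. All constants below are independent of $u$ and $g$.

\emph{Step 1: a Morawetz inequality that ignores $B_c$.} Let $\Lambda=\log(1/c)$ and $\psi=\psi_0(\Lambda^{-1}\log|x|)$, where $\psi_0$ is smooth and nondecreasing, vanishes on $(-\infty,-1]$, and equals $1$ on $[-\frac12,\infty)$. Let $a$ be radial, with $da=\psi^{12}d\jp x$ and $a=\jp x$ for $|x|\ge c^{1/2}$. Since $\psi$ is nondecreasing and $\Delta^2\jp x\le0$,
\[
\Hess a\gtrsim\psi^{12}\jp x^{-3}g,\qquad\Delta_ga\gtrsim\psi^{12}\jp x^{-1},\qquad\Delta_g^2a\le C(\Lambda^{-1}+\eps)\psi^9|x|^{-2}1_{c\le|x|\le1}.
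\]
Set
\[
D(t)=\int\psi^{12}\bigl(\jp x^{-3}|\nabla u|^2+\jp x^{-1}|u|^6\bigr)dx,\qquad\kappa=\Lambda(\Lambda^{-1}+\eps)^{3/2}.
\]
We can make $\kappa$ as small as we like by choosing first $c$ and then $\eps$. By Young's inequality, $\int(\Delta_g^2a)|u|^2$ is at most a small multiple of $D$ plus $C\kappa$.

For $T\ge2$, let $M(t)$ be the quantity differentiated in \eqref{e:mor} for the weight $(1-\chi(x/T))a$. By the hypothesis on $n_2$, the region $|x|\ge T$ contributes errors of size $O(T^{-2})$. Thus, for any dyadic $K\ge1$,
\[
D\le CM'+C(\kappa+T^{-2}),\qquad|M|\le C_KD^{2/3}+C\sum_{K\le R\le2T}R\,n_2(R)^2,
\]
with $R$ dyadic. Integrating against $e^{-|t-t_0|/T}$ and using Young's inequality, we obtain
\begin{equation}\label{e:D}
\int e^{-|t-t_0|/T}D\,dt\lesssim T\kappa+T^{-1}+C_KT^{-2}+\sum_{K\le R\le2T}R\,n_2(R)^2 .
\end{equation}

\emph{Step 2: the far region.} With $K=1$, \eqref{e:D} shows that $\int_JD\lesssim T\kappa+\log T$ if $|J|=T$. For $|x|\ge1$ we have $|u|\lesssim|x|^{-1}$, so
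\[
\int_{|x|\ge1}|u|^5\lesssim D^{1/6}\Bigl(\int_{|x|\ge1}|x|^{1/5}|u|^{24/5}\Bigr)^{5/6}\lesssim D^{1/6}.
\]
The term $[\Delta,\chi]u$ obeys the same $L^1$ bound, being both $O(1)$ and $O(D^{1/6}+D^{1/2})$. Hence
\[
I(R)\lesssim(\kappa+R^{-2}\log R)^{1/6}\lesssim\kappa^{1/6}+R^{-1/4}.
\]
Iterating \eqref{e:rec} from $\sigma=2$ gives, for $R$ larger than an absolute constant,
\begin{equation}\label{e:far}
n_{k+2}(R)\lesssim R^{-1/2}(\kappa^{1/6}+R^{-1/4}).
\end{equation}
Fix $R_1$ so that, for all small $\kappa$, we have $n_{k+2}(R)\le\eta'R^{-1/2}$ for $R\ge R_1$ and $\|u\|_{L^\infty C^k(A_{R_1})}\le1$.

\emph{Step 3: the near region.} Inserting \eqref{e:far} in \eqref{e:D} gives, for large $K$,
\[
\|D\|_{L^1_u}\lesssim T\kappa+T^{-1}+C_KT^{-2}+\kappa^{1/3}\log T+K^{-1/2}.
\]
This can be made arbitrarily small by choosing $K$, then $T$, then $\kappa$. Lemma \ref{l:epsreg} now bounds $u$ in $C^{23}$ for $\frac14\le|x|\le4R_1$, and the equation bounds $u_t$ there. Since $u$ is arbitrarily small in $L^6_uL^6$, it is arbitrarily small in $L^\infty H^{22}$ on this region, by interpolation. The claim follows.
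\end{proof}

\section{A radiation lemma}\label{s:rad}

In this section and the next we work only in $\{|x|>\frac12\}$. Fix a sufficiently small absolute constant $\eta>0$, and let $\cX_0=\{h\in\cX:\|h\|_{C^{10}}<\eta\}$. For $h\in\cX_0$ and $n\ge1$, let $\mathcal K_n(h)$ be the set of smooth solutions of $\cP u=F(u)$ on $\R\times\{|x|>\frac12\}$, with $g=\delta+h$, that satisfy \eqref{e:small} and
\begin{gather}
|\partial_t^ju|\le n^{j+1}j!\ \text{ for all }j,\qquad|Zu|+|x||\nabla Zu|\le n|x|^{-2},\label{e:Kn1}\\
\inf_{\tau\in\R}\ \sup_{|t|\le n,\ 1\le|x|\le2}|u_t-i\tau u|\ge1/n.\label{e:Kn2}
\end{gather}
By elliptic regularity, each derivative of such a solution is bounded on $\R\times K$ for compact $K$. We shall often use the following consequence of the Arzel\`a--Ascoli theorem. If $h_j\to h\in\cX_0$ in $C^{10}$ and $u_j\in\mathcal K_n(h_j)$, then a subsequence of $u_j$ converges in $C^9_{loc}$ to an element of $\mathcal K_n(h)$.

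Suppose that $h\in\cX_0$ is radial on $\{|x|\ge r_1\}$, where $\frac34\le r_1<1$. Let $g_*$ be the $O(3)$-average of $g=\delta+h$. There is a radial coordinate $s$, vanishing at $|x|=r_1$, in which
\[
g_*=p(s)(ds^2+d\omega^2),\qquad\omega\in S^2.
\]
Here $p=p_\infty e^{2s}$ for $|x|\ge1$, with $p_\infty\sim1$, and $\gamma:=p'/2p=1+O(\eta)$ in $C^2$.

\begin{prop}\label{p:rad}
Let $h$ be as above, and let $\Pi$ be an oriented plane through $0$ with polar angle $\varphi$. Let $b$ be real, smooth, and compactly supported in $\{r_1<|x|<1\}\setminus\Pi^\perp$. There are $h_M\to h$ in $\cX$, with $h_M=h$ off $\supp b$, such that every subsequential limit $u$ of solutions $u_M\in\mathcal K_n(h_M)$ satisfies
\begin{equation}\label{e:constraint}
\int_\Pi b\,(u_s-iu_\varphi)\,ds\,d\varphi\in H^\infty.
\end{equation}
\end{prop}

\subsection{A weighted estimate}
We have $p^{5/4}(i\partial_t+\Delta_{g_*})p^{-1/4}=\cL$, where
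\[
\cL=ip\,\partial_t+\partial_s^2+\Delta_\omega-\tfrac14-q(s).
\]
The function $q=p^{-1/4}(p^{1/4})''-\frac14$ is $O(\eta)$ and vanishes for $|x|\ge1$. Let
\[
\theta=e^{-s}\jp{(t-t_0)e^{-2s}}^{-21/40},
\]
so that $\int\theta^2dt$ is constant. With respect to $dt\,ds\,d\omega$, define
\begin{align*}
\|w\|_{(\mu)}&=\sup_{t_0}\|e^{(\mu+2/5)s}\theta\,(w,w_t)\|_{L^2},\\
[w]_\mu&=\|e^{(\mu+1/3)s}w\|_{L^\infty}+\sup_{t_0}\|e^{(\mu+2/5)s}\theta w_t\|_{L^2_tL^\infty_{s,\omega}}.
\end{align*}

\begin{lma}\label{l:weight}
Let $1\le\mu\le\ell$. Let $w(t,s)$ be smooth, with values in the spherical harmonics of degree $\ell$. Suppose it vanishes near $|x|=\frac12$, and $|w|+|w_s|=O(e^{-3s/2})$ uniformly in $t$. Then, with an absolute constant,
\[
\ell\|w\|_{(\mu)}+\ell^{-2}[w]_\mu\lesssim\|\cL w\|_{(\mu)}.
\]
\end{lma}

\begin{proof}
Put $\nu=\ell+\frac12$ and let $\kappa$ be a small absolute constant. Let $\Theta$ be smooth and convex, with $\Theta=0$ on $(-\infty,0]$, $\Theta''\le\kappa$, and $\Theta'=\frac{21}{20}$ near $+\infty$. Let $m$ be smooth and concave, with $m=\mu s$ for $s\le s_1$, $|m''|\le\kappa$, and $m'=1$ near $+\infty$. Define
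\[
\Phi=m(s)-\tfrac35s-\Theta\bigl(\tfrac12\log(\kappa|t-t_0|)-s\bigr),\qquad\beta=\Phi_s,\qquad y=e^\Phi w .
\]
Then $e^\Phi\sim e^{m(s)+2s/5}\theta$, so $y,y_s\in L^2$. Moreover
\[
\tfrac25\le\beta\le\mu+\tfrac9{20}\le\nu-\tfrac1{20},\qquad|\beta_s|+p|\Phi_t|\lesssim\kappa,
\]
and
\[
e^\Phi\cL w=ipy_t+y_{ss}-2\beta y_s-(\nu^2-\beta^2)y+O(\kappa+\eta)y .
\]
Multiply by $-(\bar y_s+\gamma\bar y)$, take real parts and integrate. To justify this, insert cutoffs in $t$ and $s$ and remove first the one in $t$. The term with $y_t$ drops out. Indeed, if $Q(s)=\iint iy_t\bar y\,dt\,d\omega$, that term equals $-\frac12\int(pQ)'ds=0$. What remains is
\[
\int(2\beta+\gamma)|y_s|^2+\bigl[\gamma(\nu^2-\beta^2)+O((\kappa+\eta)\nu)\bigr]|y|^2\lesssim\bigl(\|e^\Phi\cL w\|_2+(\kappa+\eta)\|y\|_2\bigr)(\|y_s\|_2+\|y\|_2).
\]
Since $\nu^2-\beta^2\ge\nu/20$, this bounds $\|y\|_2+\|y_s\|_2$ uniformly in $s_1$. By Fatou's lemma $y,y_s\in L^2$ also for $m=\mu s$, and so the inequality holds for that weight.

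If $\mu\ge\nu/2$, both coefficients on the left are now $\gtrsim\nu$. If $\mu<\nu/2$, they are $\gtrsim1$ and $\gtrsim\nu^2$. In either case
\begin{equation}\label{e:L2}
\ell\|e^\Phi w\|_2+\|e^\Phi w_s\|_2+\|\partial_s(e^\Phi w)\|_2\lesssim\|e^\Phi\cL w\|_2 .
\end{equation}
Applying this to difference quotients in $t$ bounds the same norms of $w_t$ by $\|\cL w\|_{(\mu)}$. Harmonics of degree $\ell$ satisfy $\|\cdot\|_{L^\infty(S^2)}\lesssim\ell^{1/2}\|\cdot\|_{L^2(S^2)}$. With Sobolev embedding in $s$, this proves everything except the $L^\infty$ bound.

For that bound, fix $(t_0,s_0)$ and let $\alpha=e^{-(\mu+2/5)s_0}\|\cL w\|_{(\mu)}$. Use the variables $t'=e^{-2s_0}(t-t_0)$ and $\rho=e^{-s_0}\int_{s_0}^s\sqrt p$. Cut $w$ off smoothly to $|t'|\le1$, $|s-s_0|\le1/\ell$. The result solves $(i\partial_{t'}+\partial_\rho^2)\tilde w=G$, with $|G|\lesssim|\cL w|+\ell^2|w|+\ell|w_s|$ on this box. By \eqref{e:L2}, $\|G\|_{L^2_{t'}L^2}\lesssim\ell\alpha$. By Sobolev embedding in $t$, $\|G\|_{L^\infty_{t'}L^2}\lesssim\ell\alpha e^{s_0}$. Hence $\|G\|_{L^{15/7}_{t'}L^2}\lesssim\ell\alpha e^{s_0/15}$. The one-dimensional Schr\"odinger kernel is $O(|t'|^{-1/2})$, which lies in $L^{15/8}_{loc}$. Duhamel's formula therefore gives $\|w(t_0,s_0)\|_{L^2(S^2)}\lesssim\ell\alpha e^{s_0/15}$. Since $\frac25-\frac1{15}=\frac13$, this suffices.
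\end{proof}

We also need a product estimate. If $\mu=\mu_1+\dots+\mu_5$, then
\begin{equation}\label{e:alg}
\|1_{s>0}w_1\cdots w_5\|_{(\mu+2/5)}+\|1_{s>0}e^{(\mu+26/15)s}\theta\,w_1\cdots w_5\|_{L^2}\lesssim\|w_1\|_{(\mu_1)}\prod_{i=2}^5[w_i]_{\mu_i}.
\end{equation}
This follows by placing $w_2,\dots,w_5$ in $L^\infty$, unless $\partial_t$ falls on one of them. In that case place that factor in $L^2_tL^\infty$, and use the bound $\|e^{(\mu_1-3/5)s}w_1\|_{L^\infty_tL^2}\lesssim\|w_1\|_{(\mu_1)}$, which is Sobolev embedding in $t$.

\subsection{Proof of Proposition \ref{p:rad}}
Take $\Pi=\{x_3=0\}$, and let $Y_M=c_M(\omega_1+i\omega_2)^M$ be normalized in $L^2(S^2)$. Define $h_M$ by $\delta+h_M=e^{2\sigma_M}g$, where
\[
\sigma_M=M^{-9/2}\,p^{-1/4}b\,e^{-(M+1/2)s}(Y_M+\bar Y_M).
\]
Since $s>0$ on $\supp b$, we have $\sigma_M\to0$ in $C^\infty$.

Let $v=\zeta p^{1/4}u_M$, where $\zeta$ is a fixed radial cutoff that vanishes near $|x|=\frac12$ and equals $1$ for $|x|\ge\frac34$. Since $\Delta_{e^{2\sigma}g}=e^{-2\sigma}(\Delta_g+\jp{\nabla\sigma,\nabla\,\cdot}_g)$,
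\begin{gather*}
\cL v=1_{s>0}F(v)+f+S,\\
S=-p^{1/4}(\partial_s\sigma_M\,\partial_su_M+\nabla_\omega\sigma_M\cdot\nabla_\omega u_M)+p^{5/4}(e^{2\sigma_M}-1)(F(u_M)-i\partial_tu_M).
\end{gather*}
The term $f$ collects everything supported in $s\le0$, including the effects of $\zeta$ and of $g-g_*$.

\emph{Step 1: decay of the harmonics.} A subscript $\ell$ denotes the component of degree $\ell$, and $\ell\wedge N=\min(\ell,N)$. By \eqref{e:small}, $f$ and $f_t$ are $O(\eta)$ in $C^5(S^2)$. So $\|f_\ell\|_{(\mu)}\lesssim\eta\ell^{-5}$ for all $\mu\ge0$.

Also $S=M^{-7/2}e^{-Ms}(Y_MG_1+\bar Y_MG_2)$, where $G_i$ is supported in $\supp b$, and $G_i$ and $\partial_tG_i$ are bounded in $C^6(S^2)$ uniformly in $M$. Only harmonics of $G_i$ of degree at least $|\ell-M|$ contribute to $S_\ell$. Hence
\[
\|S_\ell\|_{(\mu)}\le C_bM^{-7/2}\jp{\ell-M}^{-5}\qquad(\mu\le M).
\]

For $1\le N\le M$ set
\[
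\cA_N=\sum_{\ell\ge0}\jp\ell^4\|v_\ell\|_{(\ell\wedge N)}+\jp\ell[v_\ell]_{\ell\wedge N}.
\]
The term $\ell=0$ is $O(\eta)$, because $|v|+|v_t|\lesssim\eta e^{-s/2}$. By \eqref{e:Kn1}, Lemma \ref{l:weight} applies to every $\ell\ge1$. So
\[
\cA_N\le C\eta+C_bM^{-1/2}+C\sum_{\ell\ge1}\ell^3\|1_{s>0}F(v)_\ell\|_{(\ell\wedge N)}.
\]
For $N=1$ the last sum is $O(\eta^5)$, by \eqref{e:small}.

For larger $N$, expand $F(v)$ into products of components of degrees $\ell_1\ge\dots\ge\ell_5$. Such a product contains only degrees $\ell$ with $|\ell-\ell_1|\le\ell_2+\dots+\ell_5$. There are $O(\jp{\ell_2})$ of these. Each satisfies $\ell\le5\ell_1$ and $\ell\wedge(N+\frac13)\le\frac25+\sum_i\ell_i\wedge N$. So \eqref{e:alg} gives
\[
\cA_{N+1/3}\le C\eta+C_bM^{-1/2}+C\cA_N^5,
\]
with $C$ absolute. As $\eta$ is small, induction on $N$ gives $\cA_M\le1$ for large $M$.

\emph{Step 2: testing against free waves.} Let $\nu=M+\frac12$ and $V=\int v\bar Y_M\,d\omega$. Then
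\begin{equation}\label{e:V}
(ip_\infty e^{2s}\partial_t+\partial_s^2-\nu^2)V=\int S\bar Y_M\,d\omega+\mathcal E .
\end{equation}
Here $\mathcal E$ consists of the $Y_M$-components of $1_{s>0}F(v)$ and $f$, and of $qV-i(p-p_\infty e^{2s})V_t$, which vanishes for $|x|\ge1$. By Step 1 and \eqref{e:alg}, with $t_0=0$,
\begin{equation}\label{e:E}
\|e^{(M+26/15)s}\theta\,\mathcal E\|_{L^2}\lesssim M^{-4}.
\end{equation}

Let $j_\nu(r)=\Gamma(\nu+1)(2/r)^\nu J_\nu(r)$. This is the Fourier transform of the probability measure on $[-1,1]$ with density proportional to $(1-\xi^2)^{\nu-1/2}$. So all its derivatives are bounded by $1$, and $j_\nu\to1$ in $C^\infty_{loc}$. For $\psi\in C_0^\infty((0,\infty))$, the function
\[
z(t,s)=e^{\nu s}\int\psi(\tau)e^{i\tau t}j_\nu(\sqrt{\tau p_\infty}\,e^s)\,d\tau
\]
is annihilated by the transpose of the operator in \eqref{e:V}. By Plancherel's theorem and the bound $\theta^{-1}\lesssim e^s+|t|e^{-s}$, we have $\|z/\theta\|_{L^2_t}\lesssim e^{(M+3/2)s}$ uniformly in $M$.

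For fixed $M$, the bound $O(r^{-1/2})$ for $J_\nu$ and its derivatives gives $\|z\|_{L^1_t}+\|z_s\|_{L^1_t}=O(e^s)$. On the other hand $|V|+|V_s|=O(e^{-3s/2})$. So no boundary terms arise when we integrate \eqref{e:V} against $z$. Since $\frac{26}{15}>\frac32$, \eqref{e:E} yields
\begin{equation}\label{e:moment}
M^{7/2}\iiint S\,\bar Y_M\,z\,d\omega\,ds\,dt=O(M^{-1/2}).
\end{equation}

We compute the limit of the left side. Uniformly for bounded $s$, the function $e^{-\nu s}z$ tends in $L^1_t$ to $\Psi(t)=\int\psi e^{i\tau t}d\tau$. Only the terms of $S$ in which a derivative produces a factor $M$ survive. Those containing $\bar Y_M^2$ tend to zero, by one integration by parts in $\varphi$. The measures $|Y_M|^2d\omega$ converge to $d\varphi/2\pi$ on the equator, where $M^{-1}\nabla_\omega\log Y_M=i\nabla_\omega\varphi$. So \eqref{e:moment} becomes
\[
\int\Psi(t)\int_\Pi b\,(u_s-iu_\varphi)\,ds\,d\varphi\,dt=0 .
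\]
As $\psi$ was arbitrary, this is \eqref{e:constraint}. \qed

\section{Generic rigidity}\label{s:gen}

\begin{prop}\label{p:gen}
For each $n$, the set $\mathcal B_n=\{h\in\cX_0:\mathcal K_n(h)\ne\emptyset\}$ is nowhere dense in $\cX$.
\end{prop}

The proof reduces to a statement about functions of $t$ alone. Write $\cN(w)=F(w)-iw_t$.

\begin{lma}\label{l:ode}
Let $a(t)$ be bounded together with all its derivatives, and let $k_1\ge0$. Suppose that for each real polynomial $Q$ divisible by $x^{k_1+1}$, the formal power series in $x$ that solves
\[
V_{xx}=Q(x)^2\cN(V),\qquad V(0)=a,\quad V_x(0)=0
\]
has all its coefficients of positive degree in $H^\infty$. Then $a(t)=a(0)e^{i\tau t}$ for some $\tau\in\R$.
\end{lma}

\begin{proof}
For a positive measure $m$ on an interval $[0,x_*]$, solve
\[
V(x)=a+\lambda\int(x-x')_+\,\cN(V(x'))\,dm(x')
\]
as a formal series $a+\sum_{j\ge1}\lambda^jV_j(x)$. By induction, each $V_j$ takes values in a finite-dimensional space of functions of $t$ that does not depend on $m$. Also $V_j$ converges uniformly in $x$ when $m$ converges weakly.

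If $dm=Q^2dx$, then $V_j(x)\in H^\infty$, by the hypothesis for $\sqrt\lambda\,Q$. The admissible $Q$ are dense in $L^2(0,x_*)$. So $V_j(x)\in H^\infty$ for every $m$. If $m$ is a finite sum of point masses, the series terminates and $V$ is piecewise affine, with slopes in $H^\infty$.

In other words, let $\mathcal O$ be the set of pairs obtained from $(a,0)$ by finitely many moves
\[
(V,W)\mapsto(V+\lambda W,W),\qquad(V,W)\mapsto(V,W+\lambda\cN(V)),\qquad\lambda\ge0 .
\]
Then $W\in H^\infty$ whenever $(V,W)\in\mathcal O$.

Starting from such a pair, make the first move with parameter $\lambda$, and then alternate the two moves with parameter $1$. After $j$ moves of the second kind, the second component is a polynomial in $\lambda$. Its coefficient of $\lambda^{5^j}$ is $|W|^{5^j-1}W$, which therefore lies in $H^\infty$. By Lemma \ref{l:hardy}, $|W|$ is constant.

The same holds for $|W+\lambda\cN(V)|$ for all $\lambda\ge0$. So $\cN(V)\bar W$ has constant modulus and constant real part. Being continuous, it is constant.

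Apply this to $(a+\lambda b,b)\in\mathcal O$, where $b=\cN(a)$. The coefficient of $\lambda^4$ in $\cN(a+\lambda b)\bar b$ is $|b|^4(3a\bar b+2\bar ab)$. If $b\ne0$, it follows that $a\bar b$ is constant. Then $|a|$ is constant and $b$ is a constant multiple of $a$, so $a_t$ is a constant multiple of $a$. If $b=0$, then $ia_t=|a|^4a$. In both cases the conclusion follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:gen}]
The set $\mathcal B_n$ is closed in $\cX_0$. Suppose it has nonempty interior. Tensors vanishing near $|x|=1$ are dense in $\cX$. So $\mathcal B_n$ contains a set
\[
\mathcal U=\{h\in\cX:\|h-h_0\|_{C^{k_1}}<\eps_2\},
\]
where $k_1\ge10$ and $h_0=0$ for $|x|\ge r_1$, with $\frac34\le r_1<1$. Let $\Sigma=\{r_1<|x|<1\}$.

\emph{Step 1. If $h\in\mathcal U$ is radial on $\Sigma$, then some $u\in\mathcal K_n(h)$ has $u_r(\cdot,x)\in H^\infty$ for all $x\in\Sigma$.}

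Consider finitely many pairs $(b_i,\Pi_i)$ as in Proposition \ref{p:rad}, with the $b_i$ supported in disjoint closed shells, numbered from the inside out. We claim that some $u\in\mathcal K_n(h)$ satisfies \eqref{e:constraint} for all of them. We use induction on their number, allowing any $h\in\mathcal U$ that is radial outside a ball disjoint from the shells.

Let $h_M$ be the sequence associated with $(b_1,\Pi_1)$. For large $M$ it lies in $\mathcal U$, and it equals $h$ outside the first shell. By induction there is $u_M\in\mathcal K_n(h_M)$ that satisfies the remaining conditions. Any subsequential limit satisfies them all.

Now choose a dense sequence of pairs $(x_i,\Pi_i)$ with $x_i\in\Sigma\cap\Pi_i$ and with the $|x_i|$ distinct. Apply the claim to the first $j$ pairs, with $b_i\ge0$ supported within $1/j$ of $x_i$, and let $j\to\infty$. We obtain $u\in\mathcal K_n(h)$ with $(u_s-iu_\varphi)(\cdot,x)\in H^\infty$ for each pair in the sequence, and hence for every pair $(x,\Pi)$. Adding the two orientations of $\Pi$ gives $u_s\in H^\infty$.

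\emph{Step 2: radial perturbations.} Let $y=-1/|x|$ and consider the metrics $\mu(y)^2dy^2+\mu(y)\,d\omega^2$ on $\Sigma$. The Euclidean metric is $\mu=y^{-2}$. The equation becomes
\begin{equation}\label{e:y}
u_{yy}=\mu^2\cN(u)-\mu\Delta_\omega u .
\end{equation}
Let $P$ be a real polynomial that vanishes to order at least $k_1+1$ at $0$. Say that $u$ has property $(y_0,P)$ if the following holds. Solve \eqref{e:y} with $\mu=y^{-2}+P(y-y_0)$ as a formal series in $y-y_0$, with the Cauchy data of $u$ at $y_0$. Then, for every $\omega$, the coefficients of positive degree lie in $H^\infty$. These coefficients are polynomials in the jet of $\mu$ and in the $(t,\omega)$-derivatives of the Cauchy data and their conjugates.

We claim that some $u\in\mathcal K_n(h_0)$ has property $(y_0,P)$ for all spheres $\{y=y_0\}\subset\Sigma$ and all $P$. Choose a sequence $(y_i,P_i)$, with the $y_i$ distinct, in which each rational $P$ occurs with a dense set of $y_i$. For each $j$, take
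\[
\mu=y^{-2}+\sum_{i\le j}P_i(y-y_i)\,\zeta\bigl((y-y_i)/\kappa_j\bigr)
\]
on $\Sigma$, and leave $h_0$ unchanged elsewhere. Here $\zeta\in C_0^\infty$ equals $1$ near $0$. If $\kappa_j$ is small enough, the terms have disjoint supports in $\Sigma$, and the resulting tensor $h^{(j)}$ lies in $\mathcal U$ and within $1/j$ of $h_0$ in $C^{k_1}$.

Let $u_j\in\mathcal K_n(h^{(j)})$ be given by Step 1. All its $y$-derivatives of positive order lie in $H^\infty$. So it has property $(y_i,P_i)$ for $i\le j$.

On $\Sigma$ the rotations commute with $\Delta_g$, so $\Delta_gZ^\alpha\partial_t^lu_j=Z^\alpha\partial_t^l\cN(u_j)$. Start from \eqref{e:Kn1}, and use interior gradient estimates and induction on $|\alpha|$. It follows that $Z^\alpha\partial_t^lu_j$ and its gradient are bounded on $\R\times K$, uniformly in $j$, for each compact $K\subset\Sigma$. So the properties $(y_i,P_i)$ pass to a subsequential limit $u\in\mathcal K_n(h_0)$. The claim follows by continuity in $(y_0,P)$.

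\emph{Step 3: conclusion.} Given $Q$ as in Lemma \ref{l:ode}, take $P(z)=\kappa^{-1}Q(z/\kappa)$ and put $y=y_0+\kappa x$. The formal solution $V$ then satisfies
\[
V_{xx}=(\kappa y^{-2}+Q)^2\cN(V)-\kappa(\kappa y^{-2}+Q)\Delta_\omega V,\qquad V(0)=u|_{y_0},\quad V_x(0)=\kappa u_y|_{y_0}.
\]
Its coefficients are polynomials in $\kappa$. Letting $\kappa\to0$, we see that $u$ satisfies the hypothesis of Lemma \ref{l:ode} at each point of $\Sigma$.

Hence $u(t,x)=u(0,x)e^{i\tau(x)t}$ on $\Sigma$. Where $u(0,x)\ne0$ the function $\tau$ is smooth, and it is locally constant because $\nabla u$ is bounded in time. So for some $\tau\in\R$, the function $w=u_t-i\tau u$ vanishes on $\R\times B$ for some ball $B$. It solves the linearized equation, so $|\cP w|\le5|u|^4|w|$. By Lemma \ref{l:uc}, $w=0$ everywhere. This contradicts \eqref{e:Kn2}.
\end{proof}

\section{Scattering for generic metric perturbations}\label{s:end}

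\begin{proof}[Proof of Theorem \ref{t:generic}]
Let $\eta$ be as in Section \ref{s:rad}, and take $c,\eps,k$ from Proposition \ref{p:univ}. We may assume that $c<\frac14$, $\eps\le\eta$ and $k\ge10$. The set $\mathcal B=\bigcup_n\mathcal B_n$ is meagre by Proposition \ref{p:gen}.

Let $g\in\mathcal M$, let $h$ be the restriction of $g-\delta$, and suppose $h\notin\mathcal B$. By Theorem \ref{t:jao}, it suffices to show that every almost-periodic solution $u$ is zero.

By Propositions \ref{p:reg} and \ref{p:univ}, $u$ satisfies \eqref{e:small}, and it satisfies \eqref{e:Kn1} for all large $n$. Since $\mathcal K_n(h)$ is empty, \eqref{e:Kn2} fails for all large $n$. Hence $u_t=i\tau u$ on $\R\times\{1\le|x|\le2\}$ for some $\tau\in\R$. By Lemma \ref{l:uc} this holds everywhere. Thus $u=e^{i\tau t}\phi$, where
\[
-\Delta_g\phi+|\phi|^4\phi=-\tau\phi .
\]
If $\tau\ne0$, then $\phi\in\dot H^1\cap\dot H^{-1}\subset L^2$. If $\tau\ge0$, pairing with $\phi$ gives $\phi=0$. If $\tau<0$, we use Kato's theorem \cite{Kato}: an $L^2$ solution of $(-\Delta+V)\phi=\lambda\phi$ outside a ball, with $\lambda>0$ and $V=o(|x|^{-1})$, vanishes near infinity. Then $u=0$ by Lemma \ref{l:uc}.

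For the last assertion, note that nontrapping is an open condition. Restriction to $\{|x|\ge\frac12\}$ is a continuous linear surjection of Fr\'echet spaces, hence an open map. So the preimage of $\mathcal B$ is meagre.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:dense}]
Let $C_0=1/c$. By scaling we may assume $R=c$. By Baire's theorem there are $h_j\in\cX\setminus\mathcal B$ tending to $0$. Extend them to tensors supported in $\{\frac14\le|x|\le1\}$ that still tend to $0$ in $C^\infty$. After discarding finitely many, we have $\|h_j\|_{C^k}<\eps$, and $|x|^2$ is uniformly convex for $\delta+h_j$.

Let $g=g_0+h_j$. By convexity, a geodesic of $g$ that stays outside $B_c$ escapes to infinity, and one that leaves $\overline{B_c}$ never returns. Near $\overline{B_c}$ the geodesics of $g$ are those of $g_0$, so they do leave. Hence $g$ is nontrapping and belongs to $\mathcal M$, and Theorem \ref{t:generic} gives \eqref{e:bound}. Scattering follows from \eqref{e:bound}, the global Strichartz estimates, and linear asymptotic completeness \cite[Sections 2 and 5]{Jao}.
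\end{proof}

\end{document}
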